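# On the Kawamata–Viehweg vanishing theorem in degree one and large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^1(X,\mathcal O_X(-\lceil A\rceil))=0$ for every nef and big $\mathbb Q$-divisor $A$ on a variety of Fano type of dimension $n\ge2$, in characteristic $p$ larger than a constant $c_n$ depending only on $n$. In fact $X$ may be any normal projective variety for which $p\lceil A\rceil-c_nK_X$ is pseudo-effective. Examples show that $c_n$ must depend on $n$, and that in this generality the vanishing fails in every degree from $2$ to $n-1$.

## 1. Introduction

Kodaira vanishing fails in every positive characteristic, but it is expected to hold on Fano varieties when the characteristic is large compared with the dimension [Tot19]. For surfaces of del Pezzo type, Kawamata–Viehweg vanishing was proved for large $p$ by Cascini, Tanaka and Witaszek [CTW17], and in the optimal range $p>5$ by Arvidsson, Bernasconi and Lacini [ABL22]. Bhutani extended the latter result to imperfect fields [Bhu25]. Jiang has recently treated threefolds of Fano type for large $p$ [Jia26]. These proofs depend on the minimal model program, which is not available in higher dimension.

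By Serre duality, the surface theorem amounts to $H^1(X,\mathcal O_X(K_X-D))=0$. We prove this in every dimension, and for a much larger class of varieties.

**Theorem 1.1.** *For every $n\geq 2$ there is a constant $c_n$ with the following property. Let $X$ be a normal projective variety of dimension $n$ over a perfect field of characteristic $p>c_n$, with $-K_X$ pseudo-effective (for instance, $X$ of Fano type or of Calabi–Yau type). Let $D$ be a Weil divisor and $\Delta\geq0$ a $\mathbb Q$-divisor with $\lfloor\Delta\rfloor=0$, such that $D-(K_X+\Delta)$ is $\mathbb Q$-Cartier, nef and big. Then*
$$H^1(X,\mathcal O_X(K_X-D))=0.$$
*If $\mathcal O_X(D)$ is Cohen–Macaulay, then $H^i(X,\mathcal O_X(D))=0$ for $i\ge n-1$.*

Nothing is assumed about discrepancies, Cartier indices or the denominators of $\Delta$. Theorem 1.1 is a special case of a relative statement, in which $K_X$ may be positive by an amount proportional to $p$.

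**Theorem 1.2** (See Theorem 4.2)**.** *Let $\pi\colon X\to T$ be a projective surjective morphism of varieties over a perfect field of characteristic $p>c_n$, where $X$ is normal of dimension $n$ and $\dim T\le n-2$. Let $L$ be a Weil divisor such that*

1. *$L-\Delta$ is $\mathbb Q$-Cartier, $\pi$-nef and $\pi$-big for some $\mathbb Q$-divisor $\Delta\ge0$ with $\lfloor\Delta\rfloor=0$;*
2. *$pL-c_nK_X$ is $\pi$-pseudo-effective.*

*Then $R^1\pi_*\mathcal O_X(-L)=0$.*

For Cartier divisors without boundary, results of this kind go back to Ekedahl [Eke88] and Kollár [Kol96, II.6]. Kawakami and Tanaka prove one for threefolds with nef anticanonical divisor and $p>5$ [KT26]. The bend-and-break method of [Kol96] needs a lower bound for the degree of the divisor on moving curves, and $\mathbb Q$-divisors admit no such bound. For nef and big Weil divisors on normal surfaces with $\kappa(K_X)\le0$, see [Kaw22, Theorem 1.4].

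We record two consequences. The second extends Ekedahl's theorem on minimal surfaces, for large $p$, to arbitrary dimension and singularities.

**Corollary 1.3.** *Let $(X,\Delta)$ be a projective $\mathbb Q$-factorial klt threefold pair over a perfect field of characteristic $p>\max(c_3,5)$, with $-K_X$ pseudo-effective. If $D$ is a Weil divisor and $D-(K_X+\Delta)$ is nef and big, then $H^2(X,\mathcal O_X(D))=0$.*

**Corollary 1.4.** *Let $X$ be a normal projective variety of dimension $n\ge2$ over a perfect field of characteristic $p>c_n$, with $K_X$ $\mathbb Q$-Cartier, nef and big. Then $H^1(X,\mathcal O_X(-mK_X))=0$ for all $m\ge1$.*

Section 5 shows the limits of these statements.

**Theorem 1.5.** *Over an algebraically closed field of characteristic $p>0$, there exist:*

1. *for $p\ge5$, a klt Fano variety of dimension $p-2$ with an ample Weil divisor $A$ such that $H^1(X,\mathcal O_X(-A))\ne0$;*
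2. *for $2\le i\le n-1$, a smooth projective $n$-fold with $-K_X$ big and an ample $\mathbb Q$-divisor $A$, whose fractional part has smooth support, such that $H^i(X,\mathcal O_X(-\lceil A\rceil))\neq0$.*

Two things are not achieved here. The constant $c_n$ comes from a compactness argument and is not explicit, so we do not recover the value $5$ of [ABL22]. For varieties of Fano type of dimension at least four, we leave the other cohomological degrees open. By Theorem 1.5(2), they require more than bigness of $-K_X$.

### 1.1. Sketch of the proof

As in the work of Tango, Raynaud and Mukai (see [Ray78, Muk13]), a nonzero class in $H^1(X,\mathcal O_X(-L))$ yields an exact form $df$ that vanishes along $pP$, for a multiple $P$ of $L$. The boundary is contracted by a minimal model program in [ABL22]. Here we instead delete the negative part of the $\sigma$-decomposition of $L$ [Nak04].

The existence of $df$ forces $P$ to be very small. In Section 3 we deduce that $X$ has a rational fibration whose generic fibre is bounded, together with all the divisors on it where $df$ may have extra poles. The argument adapts the differentiation and gap method of [EKL95] and [HK03]. We differentiate on $X$ itself, as in the zero estimates of transcendence theory, and the hypothesis on $K_X$ controls the cost.

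If the fibre has dimension at least two, we restrict $df$ to a bounded surface. This surface lifts to $W_2$, as in [CTW17], and we contradict logarithmic Akizuki–Nakano vanishing. If the fibre is a curve, it is hyperbolic, and Keel's semi-ampleness theorem produces a function with too few poles.

## 2. Preliminaries

### 2.1. Notation

Let $X$ be normal and projective over an affine variety. A $\mathbb Q$-divisor on $X$ is *big* if it is $\mathbb Q$-linearly equivalent to an ample $\mathbb Q$-Cartier divisor plus an effective one. It is *pseudo-effective* if its sum with every ample $\mathbb Q$-divisor is big. Over a general base these notions are defined locally on the base.

We write $D\preceq D'$ if $D'-D$ is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor. The letter $q$ denotes a power $p^e$ of $p$. In Sections 2 and 3 the ground field $k$ is algebraically closed.

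### 2.2. Heights and jets

Let $U$ be a smooth quasi-projective variety of dimension $n$ with function field $\mathcal K$. Fix a divisor $P$ on $U$ that is *big* in the following sense: for every divisor $D$, we have $H^0(U,mP-D)\ne0$ for all $m\gg0$. Then every element of $\mathcal K$ is a ratio of two sections of some $mP$.

A *linear system* is a nonzero finite-dimensional $k$-subspace $W\subset\mathcal K$. On a normal model $Z$ of $\mathcal K$, let $D_Z(W)$ be the smallest divisor with $W\subset H^0(Z,D_Z(W))$. The *height* of $W$ is
$$h(W)=\inf\{s\in\mathbb Q_{\ge0}: D_U(W)\preceq sP\}.$$
It is monotone in $W$, it is unchanged on multiplying $W$ by a nonzero function, and $h(WW')\le h(W)+h(W')$. For a function, put $h(\varphi)=h(\langle1,\varphi\rangle)$. Then $h(1/\varphi)=h(\varphi)$, and both $h(\varphi+\psi)$ and $h(\varphi\psi)$ are at most $h(\varphi)+h(\psi)$.

The next lemma is a form of Eisenstein's estimate for the denominators of an algebraic power series.

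**Lemma 2.1.** *Let $x_1,\dots,x_n$ be a separating transcendence basis of $\mathcal K$, with Hasse derivatives $\partial^{[\alpha]}$. Put $G_0=\sum(x_i)_\infty$ and $R=\operatorname{div}(dx_1\wedge\dots\wedge dx_n)+3G_0$. Then $R\ge G_0$, the $x_i$ are étale coordinates outside $R$, and every divisor $G\ge(4n+3)R$ satisfies*
$$\partial^{[\alpha]}H^0(U,mG)\subset H^0(U,(m+|\alpha|)G).$$

*Proof.* The first two claims hold because the poles of $dx_i$ are bounded by $2(x_i)_\infty$. Along a prime divisor not in $R$, the operator $\partial^{[\alpha]}$ preserves regularity and lowers orders by at most $|\alpha|$.

Let $E$ have coefficient $\gamma\ge1$ in $R$. Choose étale coordinates $y$ at its generic point, with $y_1$ a uniformiser. For $\varphi\in\mathcal K$ we have $\sum\partial^{[\alpha]}(\varphi)\xi^\alpha=\sum\partial_y^{[\beta]}(\varphi)\delta^\beta$, where the vector $\delta$ of power series in $\xi$ solves
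$$\xi=J\delta+\sum_{|\beta|\ge2}\partial_y^{[\beta]}(x)\,\delta^\beta,\qquad J=(\partial x_i/\partial y_j).$$
The entries of $J$ have order at least $-2\gamma$, and $\det J$ has order at most $\gamma$. So the entries of $J^{-1}$ have order at least $-b$, where $b=2n\gamma$. Also $\partial^{[\beta]}_y(x_i)$ has order at least $-\gamma-|\beta|$.

Put $a=b+3\gamma$, $\delta=y_1^a\delta'$ and $\xi=y_1^{a+b}\xi'$. The equation becomes
$$y_1^bJ^{-1}\xi'=\delta'+(\text{higher terms in }\delta'),$$
with all coefficients in $\mathcal O_{U,E}$. Hence the entries of $\delta'$ lie in $\mathcal O_{U,E}[[\xi']]$, and the Taylor series of $\varphi$ lies in $\varphi\,\mathcal O_{U,E}[[\xi']]$. Thus $\partial^{[\alpha]}$ lowers orders along $E$ by at most $(a+b)|\alpha|=(4n+3)\gamma|\alpha|$. ∎

Fix an algebraically closed field $\Lambda$ of infinite transcendence degree over $k$, and write $W_\Lambda=W\otimes_k\Lambda$. A point $o\in U(\Lambda)$ is *generic* if it is given by a $k$-embedding $\mathcal K\subset\Lambda$. The generic points are conjugate under $\operatorname{Aut}(\Lambda/k)$. We denote the local ring of $U_\Lambda$ at $o$ by $(\mathcal O,\mathfrak m)$. Nonzero elements of $\mathcal K$, viewed as functions, are units in $\mathcal O$.

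We separate jets with the Frobenius trace, following [MS14].

**Lemma 2.2.** *Let $G\preceq\kappa P$ with $\kappa>0$, let $o$ be generic, and let $\mathfrak a\subset\mathcal O$ be $\mathfrak m$-primary. Suppose that $H^0(U,m_qG)_\Lambda\to\mathcal O/\mathfrak a^{[q]}$ is onto for all $q$, where $0\le m_q\le\mu q+\mathrm{const}$. Then $H^0(U,K_U+sP)_\Lambda\to\mathcal O/\mathfrak a$ is onto for every integer $s>\mu\kappa$.*

*Proof.* A multiple of $\kappa P-G$ has a section, $P$ is big, and $qs-m_q\kappa\to\infty$. So $K_U+qsP-m_qG$ has a nonzero section for $q\gg0$. Multiplying by it, we see that $H^0(U,K_U+qsP)_\Lambda$ maps onto $\mathcal O/\mathfrak a^{[q]}$. The trace $F^e_*\mathcal O(K_U+qsP)\to\mathcal O(K_U+sP)$ on $U_\Lambda$ is surjective and sends $\mathfrak a^{[q]}$ into $\mathfrak a$. ∎

### 2.3. Bounded surfaces and families of curves

The following spreading-out argument is the one used in [CTW17].

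**Lemma 2.3.** *For every $N$ there is $p_1(N)$ with the following property. Let $k'$ be algebraically closed of characteristic $p>p_1(N)$, and let $S^\circ\subset\mathbb A^4_{k'}$ be a smooth scheme of pure dimension two defined by two equations of degree at most $N$. Then $S^\circ=S\setminus B$, where $S$ is smooth and projective, $B$ is a simple normal crossing divisor, and $(S,B)$ lifts to $W_2(k')$.*

*Proof.* These schemes are parametrised by a constructible subset of an affine space over $\mathbb Z$. We use Noetherian induction on its integral strata. A stratum that does not dominate $\operatorname{Spec}\mathbb Z$ excludes one prime.

For any other stratum, the geometric generic fibre has a simple normal crossing compactification. It spreads out over a scheme $\mathcal B$ that is étale over the stratum and smooth over $\mathbb Z$. Every $k'$-point in the open image of $\mathcal B$ lifts to a $W_2(k')$-point of $\mathcal B$. ∎

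**Lemma 2.4** (cf. [Kaw22, Theorem 2.11])**.** *Let $S$ be a smooth projective surface over $k$, and $B$ a simple normal crossing divisor such that $(S,B)$ lifts to $W_2(k)$. Let $A$ be a nef and big $\mathbb R$-divisor whose fractional part is supported on $B$. Then $H^0(S,\Omega^1_S(\log B)(-\lceil A\rceil))=0$.*

*Proof.* For $\mathbb Q$-divisors this is part of the cited theorem. In general, write $A$ as an ample $\mathbb R$-divisor plus an effective one $N$. A small perturbation of the non-integral coefficients of $A$ preserves bigness and $\lceil A\rceil$. It is nef as soon as it is nonnegative on the components of $N$. These are finitely many rational linear inequalities, so a rational perturbation exists. ∎

The next argument is familiar from the proof of subadditivity of Kodaira dimension for curve fibrations [CZ15]. Recall that Weil divisors can be pulled back along an equidimensional morphism of normal varieties.

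**Lemma 2.5.** *Let $\rho\colon X'\to Z$ be an equidimensional surjective morphism of normal projective varieties, whose generic fibre $Y$ is a smooth geometrically connected curve. Let $\Sigma$ be a reduced horizontal divisor with $\Sigma|_Y$ étale over $k(Z)$ and $\deg(K_Y+\Sigma|_Y)>0$. Then some positive multiple of $K_{X'}-\rho^*K_Z+\Sigma$ has two sections with no common zero on $Y$.*

*Proof.* Over some finite extension $\mathcal K_1$ of $k(Z)$, the pointed curve $(Y,\Sigma|_Y)$ extends to a stable pointed family $(\mathcal C,\mathcal S)$ over a projective model $Z_1$ of $\mathcal K_1$. Keel's theorem [Kee99, Theorem 0.4] states that the relative log dualising sheaf of the universal stable pointed curve is semi-ample in positive characteristic. So $\omega_{\mathcal C/Z_1}(\mathcal S)^{\otimes m}$ is globally generated for some $m>0$. Let $s$ be a section of it.

Let $E\subset X'$ be a prime divisor, $\theta$ a generator of $\omega_{X'/Z}(\Sigma)$ at $E$, and $w$ an extension of $\operatorname{ord}_E$ to $k(\mathcal C)$. We claim that $w(s/\theta^m)\ge0$. This is clear if $E$ is horizontal.

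Otherwise $\rho(E)$ is a divisor, and $w$ defines a discrete valuation ring $\mathcal O_1$ of $\mathcal K_1$. The surface $\mathcal C_{\mathcal O_1}$ has singularities of type A, and $\mathcal S$ consists of disjoint sections in its smooth locus, so the pair is canonical. Hence $s$ is regular at $w$ as a relative pluricanonical form on the normalisation of $X'\times_Z\operatorname{Spec}\mathcal O_1$. By the conductor formula, the relative dualising sheaf of this normalisation is contained in the pullback of $\omega_{X'/Z}$. This proves the claim.

The norm of $s$ is therefore a section of $m[\mathcal K_1:k(Z)](K_{X'}-\rho^*K_Z+\Sigma)$. Take the norms of a section $s_0\neq0$ and of a section $s_1$ that vanishes at no point of $Y_{\mathcal K_1}$ above a zero of the norm of $s_0$. ∎

## 3. Fibrations with bounded generic fibre

We consider a sequence of pairs $(U_\nu,P_\nu)$ as in Section 2.2, all of dimension $n$, over fields $k_\nu$ of characteristic $p_\nu$. We fix a non-principal ultrafilter on the indices and omit $\nu$ from the notation. Assertions are meant for almost all $\nu$. The words *fixed* and *bounded*, and the symbols $O(\cdot)$ and $o(\cdot)$, refer to the dependence on $\nu$.

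Let $t$ be the least positive integer such that $\mathcal K$ has a separating transcendence basis with all heights at most $t$. A function or linear system is *moderate* if its height is $O(t)$.

**Theorem 3.1.** *Suppose that $p\to\infty$, $t\to\infty$ and $K_U\preceq o(t)P$. Then there are a fixed $d\ge1$, a subfield $\mathcal K_0\supset k$ of transcendence degree $r=n-d$ that is algebraically closed in $\mathcal K$, and a moderate separating transcendence basis $x_1,\dots,x_d,u_1,\dots,u_r$ of $\mathcal K$ with $u_i\in\mathcal K_0$, such that the following hold.*

1. *For a fixed $C$, every linear system $W$ satisfies $\dim_{\mathcal K_0}\mathcal K_0W\le C(1+h(W)/t)^d$.*
2. *There is a moderate linear system $M\subset\mathcal K_0$ containing $1$ such that, for each fixed rational $\delta>0$, we have $K_Z+\delta D_Z(M)\succeq0$ on every normal projective model $Z$ of $\mathcal K_0$.*
3. *There are polynomials $Q\in\mathcal K_0[x_1,\dots,x_d,y]$ and $0\ne\Phi\in\mathcal K_0[x_1,\dots,x_d]$ of bounded degree such that $Y^\circ=\{Q=0,\ \Phi\ne0\}$ has function field $\mathcal K$ and is finite étale over $\{\Phi\ne0\}\subset\mathbb A^d_{\mathcal K_0}$. Every prime divisor of $Y^\circ$ is, as a valuation, a prime divisor of $U$.*

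The proof occupies this section.

### 3.1. Base loci at a generic point

Choose a separating transcendence basis $x_1,\dots,x_n$ of height at most $t$. In the notation of Lemma 2.1, we have $G_0\preceq n(t+1)P$ and $R\preceq O(t)P$. The monomials in $x$ with exponents below $q$ lie in $H^0(U,qG_0)$ and span $\mathcal O/\mathfrak m^{[q]}$. By Lemma 2.2, $K_U+sP$ has a section for every integer $s>n(t+1)$.

Take $s=n(t+1)+t+1$ and add a member of $|K_U+sP|$ to $(4n+3)R$. This gives a divisor $G$ with
$$G\ge(4n+3)R,\qquad tP\preceq G\preceq\kappa P,\qquad\kappa=O(t).$$
If $W\ni1$ is moderate, Lemma 2.1 applied to $G+D_U(W)$ shows that the derivatives of bounded order of its elements span a moderate linear system.

Put $\mathcal A_m=H^0(U,mG)_\Lambda$ and $U_0=(U\setminus\operatorname{Supp}G)_\Lambda$. For a closed point $o\in U_0$ and an integer $a\ge1$, let $\mathbf B_a(o)\subset U_0$ be the common zero set of all $s\in\mathcal A_m$, $m\ge1$, with $\operatorname{mult}_os\ge am$. This set contains $o$ and increases with $a$.

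For $o'\in\mathbf B_a(o)$ and $0\ne s\in\mathcal A_m$ we have
$$\operatorname{mult}_os\le am+(a+1)\operatorname{mult}_{o'}s.\tag{3.1}$$
Indeed, let $j=\operatorname{mult}_{o'}s$. Some Hasse derivative of $s$ of order $j$ is nonzero at $o'$. It lies in $\mathcal A_{m+j}$, so its multiplicity at $o$ is less than $a(m+j)$. This gives (3.1), and hence
$$\mathbf B_a(o')\subset\mathbf B_{a(a+2)}(o)\quad\text{for all }o'\in\mathbf B_a(o).\tag{3.2}$$

From now on $o$ is generic, and we use it to regard $\mathcal K$ as a subfield of $\Lambda$.

**Lemma 3.2.** *There are fixed integers $b,d$ and an irreducible $d$-dimensional closed subvariety $V\subset U_0$, smooth at $o$, such that $\mathbf B_a(o)=V$ near $o$ for each fixed $a\ge b$. Moreover, there is a subfield $\mathcal K_0$, algebraically closed in $\mathcal K$, such that $V$ is defined over $\overline{\mathcal K}_0$ and $o$ is a generic point of $V$ over $\overline{\mathcal K}_0$.*

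*Proof.* The number $\dim_o\mathbf B_a(o)$ is the same for all generic points $o$. Let $d$ be its largest value as $a$ ranges over fixed integers, attained at $a=b$. Let $V$ be a $d$-dimensional component of $\mathbf B_b(o)$ through $o$. The sets $\mathbf B_a(o)$ are defined over $\mathcal K$. Let $o'$ be a generic point of $V$ over $\overline{\mathcal K}$. It specialises to $o$, so it is a generic point of $U$.

For fixed $a\ge b$, the variety $V$ is a component of $\mathbf B_{a(a+2)}(o)$, and it is the only one through $o'$. Since $\dim_{o'}\mathbf B_a(o')=d$, (3.2) gives $\mathbf B_a(o')=V$ near $o'$. Furthermore, $V$ is smooth at $o'$, and $o'$ is generic on $V$ over the smallest field of definition of $V$. By conjugation, the same statements hold at $o$.

In particular $V$ is stable under $\operatorname{Aut}(\Lambda/\mathcal K)$. So its smallest field of definition $\mathcal K_1\supset k$ lies in the perfect closure of $\mathcal K$. Take $\mathcal K_0=\mathcal K\cap\overline{\mathcal K}_1$. ∎

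Thus $\mathcal K_0$ has transcendence degree $r=n-d$. The function field of $V$ over $\overline{\mathcal K}_0$ is the compositum $\overline{\mathcal K}_0\mathcal K$, and
$$\dim_\Lambda(W_\Lambda|_V)=\dim_{\overline{\mathcal K}_0}\overline{\mathcal K}_0W.$$
We renumber the $x_i$ so that $x_1,\dots,x_d$ are étale coordinates on $V$ at $o$, and put $\tilde x_i=x_i-x_i(o)$.

For every linear system $W$ and every nonzero $s\in W_\Lambda$,
$$\operatorname{mult}_os\le(b+1)\bigl(1+h(W)/t+\operatorname{ord}_Vs\bigr).\tag{3.3}$$
To see this, put $m=\lfloor h(W)/t\rfloor+1$. Then $D_U(W)\preceq mG$, so $\varphi W^N\subset H^0(U,NmG)$ for some $N\ge1$ and $\varphi\in\mathcal K^\times$. Now apply (3.1) to $\varphi s^N$, with $o'$ generic on $V$ over a field of definition of $V$ and $s$.

### 3.2. Jets transverse to $V$

Put $\mathfrak a_j=(\tilde x_1,\dots,\tilde x_d)+\mathfrak m^j$.

**Lemma 3.3.** *We have $d\ge1$. There is a moderate linear system $\mathcal W\ni1$ such that $\mathcal W_\Lambda\to\mathcal O/\mathfrak a_j$ is onto for every fixed $j$.*

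*Proof.* Fix $a\ge b$. For some $m$ there are $s_1,\dots,s_N\in\mathcal A_m$, of multiplicity at least $am$ at $o$, whose common zero set near $o$ is $V$. Together with $\tilde x_1,\dots,\tilde x_d$ they generate an $\mathfrak m$-primary ideal. So finitely many monomials in $x$ generate $\widehat{\mathcal O}$ as a module over $\Lambda[[\tilde x_1,\dots,\tilde x_d,s_1,\dots,s_N]]$.

The ideal $\mathfrak a_j^{[q]}$ contains $\tilde x_1^q,\dots,\tilde x_d^q$ and $\mathfrak m^{(j+n)q}$. Hence $\mathcal A_{m_q}$ spans $\mathcal O/\mathfrak a_j^{[q]}$ for some $m_q\le dq+(j+n)q/a+\mathrm{const}$. By Lemma 2.2,
$$H^0(U,K_U+sP)_\Lambda\to\mathcal O/\mathfrak a_j\ \text{ is onto whenever }\ s>\kappa\bigl(d+(j+n)/a\bigr).$$

Suppose that $d=0$. With $j=2$ and $a$ large, we may take $s\le t/4$. The sections of $K_U+sP$ then separate tangent vectors at $o$. So their ratios include a separating transcendence basis of height at most $s+o(t)\le t/2$. This contradicts the definition of $t$.

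Finally, $s=\lfloor\kappa(d+1)\rfloor+1$ works for every fixed $j$, since we may take $a\ge j+n$. Choose a finite-dimensional subspace of $H^0(U,K_U+sP)$ whose $\Lambda$-span has the same image in $\mathcal O/\mathfrak m^p$, and divide it by one of its nonzero elements. ∎

Let $\Theta$ be the tangent space of $V$ at $o$, and let $\Theta^\perp\subset\mathfrak m/\mathfrak m^2$ be the conormal space. Write $\partial_i=\partial/\partial x_i$.

**Lemma 3.4.** *For every fixed $j$ and every nonzero $\xi\in\Theta^\perp$, some element of $\mathcal W_\Lambda$ has initial form $\xi^j$ at $o$. Moreover, $\Theta$ has a basis*
$$\theta_i=\partial_i+\sum_{l>d}a_{il}\partial_l\qquad(1\le i\le d)$$
*with moderate coefficients $a_{il}\in\mathcal K$.*

*Proof.* For $j<p$, let $I_j\subset\mathcal K[\partial_1,\dots,\partial_n]$ consist of the degree $j$ parts of the operators $\sum_{|\alpha|\le j}a_\alpha\partial^\alpha$ that annihilate $\mathcal W$. Composition on the left shows that $\partial_iI_j\subset I_{j+1}$ for $j+1<p$.

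By linear duality, $I_j\otimes_{\mathcal K}\Lambda$ is the annihilator of the space $\operatorname{gr}^j\mathcal W\subset\mathfrak m^j/\mathfrak m^{j+1}$ of initial forms of elements of $\mathcal W_\Lambda$. By (3.3), there is a fixed $\lambda\ge1$ such that every element of $\mathcal W_\Lambda\cap\mathfrak m^\lambda$ vanishes on $V$. Hence $\theta^\lambda\in I_\lambda\otimes\Lambda$ for all $\theta\in\Theta$.

We view elements of $I_j$ as polynomial functions on $\mathfrak m/\mathfrak m^2$, and claim that they vanish on $\Theta^\perp$ for each fixed $j$. Suppose that $H\in I_j$ does not. Then $j,r\geq1$. Let $\theta_1,\dots,\theta_d$ be a basis of $\Theta$. For every large fixed $J$, Lemma 3.3 gives
$$\binom{J+r}{r}\le\sum_{i\le J}\dim\operatorname{gr}^i\mathcal W\le\dim\bigl(\Lambda[\partial]/(\theta_1^\lambda,\dots,\theta_d^\lambda,H)\bigr)_{\le J}\le\lambda^dj\,(J+1)^{r-1}.$$
For the last inequality, filter by monomials in the $\theta_i$, and note that $\Lambda[\partial]/(\theta_1,\dots,\theta_d,H)$ is a hypersurface ring of degree $j$ in $r$ variables. The inequality is false for large $J$, which proves the claim.

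Since $H$ pairs with $\xi^j$ to give $j!\,H(\xi)$, the first assertion follows. We also see that $\Theta^\perp$ is exactly the zero set of $I_\lambda$.

The operators of order at most $\lambda$ annihilating $\mathcal W$ are the solutions of linear equations with moderate coefficients in a fixed number of unknowns. By Cramer's rule, $I_\lambda$ is spanned by boundedly many polynomials with moderate coefficients.

The moderate functions form a subfield of the ultraproduct of the fields $\mathcal K_\nu$, and this subfield has characteristic zero. The ultraproduct of the spaces $\Theta^\perp$ is a linear space that is the zero set of polynomials over this perfect subfield. It is therefore defined over that subfield, and so is its annihilator. The echelon basis of the annihilator has the required form. ∎

**Lemma 3.5.** *For a fixed $C$, every linear system $W$ satisfies $\dim(W_\Lambda|_V)\le C(1+h(W)/t)^d$.*

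*Proof.* Let $\xi_1,\dots,\xi_r$ be a basis of $\Theta^\perp$. Choose $s_i\in\mathcal W_\Lambda$ with initial form $\xi_i^\lambda$, where $\lambda$ is as above. The $s_i$ vanish on $V$, and $(\tilde x_1,\dots,\tilde x_d,s_1,\dots,s_r)$ has colength $\lambda^r$ in $\mathcal O$. Hence, in the local ring $(\mathcal O_V,\mathfrak m_V)$ of $U_0$ at $V$, the $s_i$ generate a parameter ideal $\mathfrak q$ of colength at most $\lambda^r$. In particular $\mathfrak m_V^{\lambda^r}\subset\mathfrak q$.

Put $m=\lfloor h(W)/t\rfloor+1$, and choose $W'\subset W_\Lambda$ mapping isomorphically onto $W_\Lambda|_V$. Consider
$$s=\sum_{|\beta|<m}w_\beta\, s_1^{\beta_1}\cdots s_r^{\beta_r},$$
where the $w_\beta\in W'$ are not all zero. The nonzero $w_\beta$ are units of $\mathcal O_V$, and $\operatorname{gr}_{\mathfrak q}\mathcal O_V$ is a polynomial ring over $\mathcal O_V/\mathfrak q$. So $s\notin\mathfrak q^m$, and $\operatorname{ord}_Vs<\lambda^rm$.

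Since $s\in(W\mathcal W^m)_\Lambda$, (3.3) gives $\operatorname{mult}_os<C'm$ for a fixed $C'$ independent of $W$. The tuples $(w_\beta)$ therefore inject into $\mathcal O/\mathfrak m^{C'm}$, and
$$\dim W'\cdot\binom{m-1+r}{r}\le(C'm)^n.\qquad∎$$

### 3.3. Proof of Theorem 3.1

**Step 1: linear relations descend to $\mathcal K_0$.** Let $W\ni1$ be moderate, and let $0\ne\psi\in W_\Lambda|_V$. By Lemma 3.5, the monomials of degree at most $m$ in $x_1,\dots,x_d,\psi$ are linearly dependent for some fixed $m$ independent of $\psi$. Dividing the relation by a power of $\psi$, we see that $\psi$ divides, in the local ring of $V$ at $o$, a nonzero polynomial in $x_1,\dots,x_d$ of degree at most $m$. So $\psi$ has multiplicity at most $m$ at $o$.

Choose $w_1=1,w_2,\dots,w_N\in W$ forming a basis of $\overline{\mathcal K}_0W$. The number $N$ is bounded. The derivations $\theta_i$ of $\mathcal K$ are tangent to $V$ at its generic point $o$, so they induce the derivations $\partial/\partial x_i$ of $\overline{\mathcal K}_0\mathcal K$ over $\overline{\mathcal K}_0$. Since $m<p$, the multiplicity bound shows that the matrix $(\theta^\alpha w_l)_{|\alpha|\le m}$ has rank $N$.

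Write $w\in W$ as $\sum c_l(w)w_l$ with $c_l(w)\in\overline{\mathcal K}_0$. Applying the $\theta^\alpha$ and Cramer's rule gives
$$c_l(w)=\sum_{|\alpha|\le m}b_{l\alpha}\,\theta^\alpha w,\tag{3.4}$$
where the $b_{l\alpha}\in\mathcal K$ are moderate and independent of $w$. Thus the $c_l(w)$ lie in $\mathcal K\cap\overline{\mathcal K}_0=\mathcal K_0$, and they span a moderate linear system $M(W)\ni1$.

**Step 2: separability and (1).** Let $W$ be the space of polynomials in $x_1,\dots,x_n$ of degree at most a large fixed number. By Lemma 3.5, each $x_l$ with $l>d$ satisfies a relation of that degree with $x_1,\dots,x_d$ over $\overline{\mathcal K}_0$. By Step 1, it satisfies one over the field $k(M(W))$. The degree is less than $p$, so $\mathcal K$ is separable algebraic over $k(M(W))(x_1,\dots,x_d)$.

We can therefore choose $u_1,\dots,u_r\in M(W)$ completing $x_1,\dots,x_d$ to a separating transcendence basis. The extension $\mathcal K/\mathcal K_0$ is regular, so $\mathcal K$ and $\overline{\mathcal K}_0$ are linearly disjoint over $\mathcal K_0$. Hence (1) follows from Lemma 3.5.

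**Step 3: proof of (2).** We may assume $r\ge1$. Apply Step 1 to $\mathcal W$, and let $M$ be spanned by $M(\mathcal W)$ and the $u_i$. Fix an integer $j>(r+1)/\delta$, and choose $s_i\in\mathcal W_\Lambda$ with initial form $\xi_i^{j+m}$. Extend the $c_l$ $\Lambda$-linearly. By (3.4), the functions $c_l(s_i)\in M_\Lambda$ have multiplicity at least $j$ at $o$.

The rational map $U\dashrightarrow Z$ is smooth at $o$. Let $z$ be the image of $o$. The $c_l(s_i)$ have multiplicity at least $j$ at $z$. They have an isolated common zero there, because $s_i=\sum_l c_l(s_i)w_l$ and $\{s_1=\dots=s_r=0\}$ has dimension $d$ at $o$.

Hence $\widehat{\mathcal O}_z$ is generated over the ring of power series in the $c_l(s_i)$ by finitely many monomials in $u$. So there is $J_0$, possibly depending on $\nu$, such that $(M^{J+J_0})_\Lambda$ maps onto $\mathcal O_z/\mathfrak m_z^{jJ}$ for all $J$.

Put $\ell=jJ-1$. On the smooth locus of $Z$, the bundle of principal parts of order $\ell$ of $(J+J_0)D_Z(M)$ is generically generated by global sections. Its determinant
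$$\binom{\ell+r}{r}\Bigl((J+J_0)D_Z(M)+\frac{\ell}{r+1}K_Z\Bigr)$$
therefore has a nonzero section. Since $D_Z(M)\ge0$, taking $J$ large gives (2).

**Step 4: proof of (3).** We use the regularity argument of [Klr08]. Let $X'$ be a normal projective model of $\mathcal K$ that dominates a compactification of $U$, and on which $(x_1,\dots,x_d,u)$ defines a morphism $\rho\colon X'\to\mathbb P^n$. Let $H$ be the pullback of the hyperplane at infinity. Take $K_{X'}$ to be the divisor of $dx_1\wedge\dots\wedge du_r$, so that $K_{X'}+(n+1)H\ge0$.

Let $\Xi$ be the sum of the prime divisors of $X'$ that map onto divisors and are not divisors of $U$. Put $\mathcal G=\rho_*\mathcal O(K_{X'}+\Xi)$. Outside a closed subset of $\mathbb P^n$ of codimension at least two, $\rho$ is finite and $X'$ and $\Xi$ are smooth. The trace $F^e_*\mathcal G\to\mathcal G$ is onto there. By Serre vanishing, $(F^e_*\mathcal G)(n+1)$ is $0$-regular for $e\gg0$. Thus $\mathcal G(n+1)$ is globally generated in codimension one.

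The linear system $W=H^0(X',K_{X'}+\Xi+(n+1)H)$ contains $1$. It is moderate, since $\Xi$ has no component on $U$. It spans $\mathcal K$ over $k(x_1,\dots,x_d,u)$. So a general $\varphi\in W$ generates $\mathcal K$ over $\mathcal K_0(x_1,\dots,x_d)$ and has a pole along every component of $\Xi$.

By (1), the irreducible equation $Q(x_1,\dots,x_d,\varphi)=0$ has bounded degree. Let $\Phi$ be the product of its leading coefficient and its discriminant with respect to $\varphi$. A prime divisor of $Y^\circ$ lies over a prime divisor of $\mathbb P^n$, so it appears on $X'$. It is not in $\Xi$, because $\varphi$ is regular along it. Hence it is a divisor of $U$. ∎

## 4. The vanishing theorem in large characteristic

We first turn a cohomology class into a statement about valuations. For a big Weil divisor $L$ and a prime divisor $E$, put
$$\sigma_E(L)=\inf\{\operatorname{mult}_ED:0\le D\sim_{\mathbb Q}L\}.$$
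For a big divisor $P$ on a smooth variety $U$, and a discrete valuation $v$ of its function field that is trivial on $k$, put
$$P(v)=\sup\{-v(s)/m:\ m\ge1,\ 0\ne s\in H^0(U,mP)\}.$$
We abbreviate $P(\operatorname{ord}_E)$ to $P(E)$.

**Lemma 4.1.** *Let $k$ be algebraically closed. Let $X$ be a normal variety with function field $\mathcal K$, projective and surjective over an affine variety $T$ with $\dim T\le\dim X-2$. Let $L$ be a big Weil divisor with $\sigma_E(L)<1$ for all $E$, and suppose that $H^1(X,\mathcal O_X(-L))\ne0$. Then there are a smooth open set $U\subset X$, a positive integral multiple $P$ of $L|_U$, and $f\in\mathcal K\setminus\mathcal K^p$ such that:*

* *(a) $P$ is big in the sense of Section 2.2, and $-P\not\succeq0$;*
* *(b) for each prime divisor $E$ of $U$, the number $P(E)$ is the coefficient of $E$ in $P$;*
* *(c) for each discrete valuation $v$ that is nonnegative on $\mathcal O(U)$, there is $g\in\mathcal K$ with $v(f-g^p)\ge pP(v)$.*

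*Proof.* For $v$ with centre on $X$, let $\ell(v)=\sup(-v(s)/m)$, taken over the nonzero $s\in H^0(X,mL)$ and all $m\geq1$. If $g$ is a section of $\mathcal O_X(-L)$ near the centre, then $g^ms$ is regular there, so $v(g)\ge\ell(v)$. In particular $\ell(v)$ is finite. For a prime divisor $E$ of $X$ we have $\ell(E)=\operatorname{mult}_EL-\sigma_E(L)$.

**The open set.** Let $\Sigma$ be the union of the finitely many $E$ with $\sigma_E(L)>0$, and put $U=X_{\rm reg}\setminus\Sigma$. Let $0\ne s\in H^0(U,mL)$. For a small rational $\epsilon>0$ depending only on $s$, and for every nonzero $s'\in H^0(X,m'L)$, the divisor
$$L+\frac{1-\epsilon}{m'}\operatorname{div}(s')+\frac{\epsilon}{m}\operatorname{div}(s)$$
is effective on $X$. This is because $L+\operatorname{div}(s')/m'$ has coefficient at least $\sigma_E(L)$ along each $E\subset\Sigma$.

Therefore $-(1-\epsilon)v(s')/m'-\epsilon v(s)/m\le\ell(v)$. Taking the supremum over $s'$ gives $-v(s)/m\le\ell(v)$. So $(L|_U)(v)=\ell(v)$, and (b) holds for every multiple $P$ of $L|_U$.

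Such a $P$ is big because $L$ is. The finiteness of $P(E)$ for all $E\subset X$ gives $\mathcal O(U)=\mathcal O(X)$. If $-P\succeq0$, then every divisor on $U$ is $\succeq0$, so a power of any rational function is a ratio of elements of $\mathcal O(X)$. This is impossible since $\dim X>\dim T$. Thus (a) holds.

**A vanishing statement.** Let $X'$ be a normal projective birational model of $X$ over $T$, and let $A'$ be an ample $\mathbb Q$-divisor on it. Then
$$H^1(X',\mathcal O(-\lceil mA'\rceil))=0\quad\text{for }m\gg0.\tag{4.1}$$
This is the relative Enriques–Severi–Zariski lemma. To check it, let $I$ be the irrelevant ideal of a homogeneous coordinate ring of $X'$ for a very ample multiple of $A'$. It has height at least $3$. A finite graded module $\mathcal M$ defining a divisorial sheaf satisfies
$$\operatorname{depth}\mathcal M_{\mathfrak p}+\operatorname{ht}((I+\mathfrak p)/\mathfrak p)\ge3\quad\text{for all }\mathfrak p\not\supset I.$$
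By Grothendieck's finiteness theorem [BS13, 9.5.2], $H^2_I(\mathcal M)$ is then finitely generated, so it vanishes in very negative degrees. Up to twisting, only finitely many divisorial sheaves occur in (4.1).

**The function $f$.** Represent a nonzero class by a cocycle $g_i-g_j$ on an open cover $(U_i)$ of $X$, with $g_i\in\mathcal K$. Choose an ample $\mathbb Q$-divisor $A\le L$. For sufficiently divisible $m$, let $W\subset H^0(X,mL)$ be any linear system containing generators of $\mathcal O_X(mA)$. Let $\mu\colon X'\to X$ be the normalised graph of the map defined by $W$. For rational $0<\epsilon<1$, the divisor
$$A'=(1-\epsilon)D_{X'}(W)/m+\epsilon\mu^*A$$
is ample and at least $\mu^*A$. Its coefficient along each prime divisor $E$ of $X'$ is at most $\ell(E)$.

Hence $(g_i-g_j)^q$ is a cocycle in $\mathcal O_{X'}(-\lceil qA'\rceil)$, and by (4.1) it is a coboundary for $q\gg0$. This gives an element $z$ of the perfect closure of $\mathcal K$ with
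$$v(z-g_i)\ge v(A')\quad\text{for all }v\text{ centred on }U_i.$$
If $z'$ arises from other choices of $m,W,\epsilon,q$, then a power of $z-z'$ is a global section of a negative multiple of $A$. So $z=z'$. Varying the choices, we obtain $v(z-g_i)\ge\ell(v)$ for all $v$ centred on $U_i$.

If $z$ were in $\mathcal K$, then $z-g_i$ would be a section of $\mathcal O_X(-L)$ over $U_i$, since $\sigma_E(L)<1$. The class would then be zero. So the least $q$ with $z^q\in\mathcal K$ is at least $p$. Put $f=z^q$ and $P=(q/p)L|_U$. A valuation as in (c) has a centre on some $U_i$, and $g=g_i^{q/p}$ has the required property. ∎

The following statement does not require nefness.

**Theorem 4.2.** *For every $n\ge2$ there is a constant $c_n$ with the following property. Let $X\to T$ be as in Lemma 4.1, with $\dim X=n$ and $p>c_n$. Let $L$ be a big Weil divisor such that $\sigma_E(L)<1$ for all prime divisors $E$ and $pL-c_nK_X$ is pseudo-effective. Then $H^1(X,\mathcal O_X(-L))=0$.*

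*Proof.* Suppose not, and take a counterexample with $c_n=\nu$ for each $\nu\ge1$. Lemma 4.1 gives a sequence of triples $(U,P,f)$ with $p>\nu$ and $K_U\preceq(2p/\nu)P$.

We shall use the following observation repeatedly. Suppose $f-g^p$ has order at least a real number $a$ along a prime divisor $E$ of a smooth variety. Then $df=d(f-g^p)$ is a section of $\Omega^1(\log E)(-\lceil a\rceil E)$ at $E$. If $a\in p\mathbb Z$, it is a section of $\Omega^1(-aE)$.

**Step 1: Theorem 3.1 applies.** By (b) and (c), $df$ is a nonzero section of $\Omega^1_U(-pP)$. Wedge it with $n-1$ suitable differentials from a separating transcendence basis of height at most $t$. This gives
$$pP\preceq K_U+2n(t+1)P\preceq\bigl(2p/\nu+2n(t+1)\bigr)P.$$
By (a), $p\le2p/\nu+2n(t+1)$. So $p=O(t)$, $t\to\infty$ and $K_U\preceq o(t)P$.

We adopt the notation of Theorem 3.1. The powers of an element of $\mathcal O(U)$ span linear systems of height zero, so $\mathcal O(U)\subset\mathcal K_0$ by part (1). Hence (c) applies to all discrete valuations trivial on $\mathcal K_0$.

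Let $Y\supset Y^\circ$ be the normalisation of $\mathbb P^d_{\mathcal K_0}$ in $\mathcal K$. For prime divisors $E$ of $Y^\circ$, we have $P(E)\in\mathbb Z$ by (b) and part (3). Any other prime divisor of $Y$ has bounded degree over a hypersurface of bounded degree. Its function field therefore has degree less than $p$ over a purely transcendental extension of $\mathcal K_0$, and so is separable over $\mathcal K_0$.

**Step 2: $df$ is nonzero in $\Omega^1_{\mathcal K/\mathcal K_0}$.** Otherwise $df=\sum a_i\,du_i$, say with $a_1\ne0$. Every derivation $\vartheta$ of $\mathcal K$ that extends $\partial/\partial u_1$ on $\mathcal K_0$ satisfies $\vartheta(f-g^p)=a_1$ for all $g$. We claim that $\operatorname{ord}_Ea_1\ge pP(E)$ for every prime divisor $E$ of $Y$.

If $E$ meets $Y^\circ$, take $\vartheta$ with $\vartheta x_1=\dots=\vartheta x_d=0$. It preserves $\mathcal O_{Y,E}$, and $pP(E)\in p\mathbb Z$, so the claim follows from (c).

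Otherwise, choose a uniformiser $y_1$ and lifts $y_2,\dots,y_d$ of a separating transcendence basis of the residue field over $\mathcal K_0$. These are étale coordinates over $\mathcal K_0$ at $E$. Take $\vartheta$ with $\vartheta y_i=0$ for all $i$. It does not lower orders along $E$, and the claim follows again.

Consequently, for $s\in H^0(U,mP)$, the function $a_1^ms^p$ has no poles on $Y$, so it lies in $\mathcal K_0$. Taking ratios gives $\mathcal K^p\subset\mathcal K_0$. This contradicts $d\ge1$.

**Step 3: the case $d\ge2$.** Renumber so that the coefficient of $dx_1$ in $df$ is nonzero. Let $k'$ be an algebraic closure of $\mathcal K_0(x_3,\dots,x_d)$. The base change of $Y^\circ$ along $\mathcal K_0[x_3,\dots,x_d]\to k'$ is given in $\mathbb A^4_{k'}$ by $Q=0$ and $w\Phi=1$, so Lemma 2.3 applies to it.

We obtain a connected component $S^\circ=S\setminus B$, with function field $k'\mathcal K$, such that $(S,B)$ lifts to $W_2(k')$. The form $df$ is nonzero on $S$. Put
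$$P_S=\sum_{\Gamma\subset S}P(\operatorname{ord}_\Gamma|_{\mathcal K})\,\Gamma,$$
where $\Gamma$ runs over the prime divisors of $S$. The coefficients are finite by (c).

The map $S^\circ\to Y^\circ$ is flat. So if $\Gamma\not\subset B$, then $\operatorname{ord}_\Gamma|_{\mathcal K}$ is an integer multiple of $\operatorname{ord}_E$ for a prime divisor $E$ of $Y^\circ$, and hence of $U$. By (b), $P_S$ is a finite sum whose fractional part is supported on $B$.

By definition, $P_S$ is an increasing limit of divisors $D_S(W)/m$ with $W\subset H^0(U,mP)$. These have no fixed components, so they are nef. They are big once $W$ contains $s$, $sx_1$ and $sx_2$ for some $s\neq0$. Thus $P_S$ is nef and big. By (c),
$$0\ne df\in H^0\bigl(S,\Omega^1_S(\log B)(-\lceil pP_S\rceil)\bigr).$$
This contradicts Lemma 2.4.

**Step 4: the case $d=1$.** The curve $Y$ is regular, it is smooth along $Y^\circ$, and its other closed points are separable over $\mathcal K_0$. So $Y$ is smooth. It is geometrically connected because $\mathcal K_0$ is algebraically closed in $\mathcal K$. Let $\Sigma_Y\subset Y\setminus Y^\circ$ be the set of closed points that are not divisors of $U$.

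As in Step 3, the divisor $P_Y=\sum P(E)E$ has positive degree, and $df$ is a nonzero section of $K_Y+\Sigma_Y-\lceil pP_Y\rceil$. Hence $\deg(K_Y+\Sigma_Y)>0$.

By flattening [RG71] and normalising, we find an equidimensional morphism $\rho\colon X'\to Z$ between normal projective models of $\mathcal K$ and $\mathcal K_0$, with $X'$ dominating a compactification of $U$. Its generic fibre is $Y$. Let $\Sigma'$ be the closure of $\Sigma_Y$.

By Lemma 2.5, for some $m\geq1$ there is a ratio $\psi$ of two sections of $m(K_{X'}-\rho^*K_Z+\Sigma')$ with
$$[\mathcal K:\mathcal K_0(\psi)]=m\deg(K_Y+\Sigma_Y)\ge m.$$
Theorem 3.1(2) gives $-\rho^*K_Z\preceq\delta D_{X'}(M)$. No component of $\Sigma'$ is a divisor of $U$, so
$$h(\psi)\le m\bigl(o(t)+\delta h(M)\bigr).$$

Let $W$ be spanned by a basis of $\mathcal K$ over $\mathcal K_0(\psi)$. Apply Theorem 3.1(1) to $W\langle1,\psi\rangle^J$ and let $J\to\infty$ for each $\nu$. We obtain $[\mathcal K:\mathcal K_0(\psi)]\le Ch(\psi)/t$. Therefore
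$$1\le C\bigl(o(1)+\delta h(M)/t\bigr).$$
Since $M$ is moderate, this is false for a small fixed $\delta$. ∎

*Proof of Theorems 1.1 and 1.2 and of the corollaries.* For Theorem 1.2, we may pass to the algebraic closure and to a component, and assume that $T$ is affine. Then $L$ is big. There is an effective $N$ such that $L-\Delta-\epsilon N$ is ample for all small rational $\epsilon>0$. So $\sigma_E(L)\le\operatorname{mult}_E\Delta<1$, and Theorem 4.2 applies.

For Theorem 1.1, take $T$ to be a point and $L=D-K_X$. Its last assertion follows from Serre duality for Cohen–Macaulay sheaves [KM98, Theorem 5.71], since $H^0(X,\mathcal O_X(-L))=0$ as well. For Corollary 1.3, divisorial sheaves on a $\mathbb Q$-factorial klt threefold over a perfect field of characteristic $p>5$ are Cohen–Macaulay [ABL22, Corollary 1.3]. For Corollary 1.4, take $L=mK_X$. ∎

## 5. Counterexamples

In this section $k$ is algebraically closed of characteristic $p$. We prove Theorem 1.5.

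### 5.1. A klt Fano variety of dimension $p-2$

The construction is a graded $\alpha_p$-analogue of the Godeaux–Serre quotients. Let $p\ge5$, and let $S=k[y_1,\dots,y_{p-1}]$ with $\deg y_i=i$. Define a derivation of degree one by
$$\partial y_i=y_{i+1}\quad(i<p-1),\qquad\partial y_{p-1}=y_1^p.$$
Then $\partial^p=0$, and $\partial$ vanishes only at the origin. Put $R=\ker\partial$ and $X=\operatorname{Proj}R$.

Away from the vertex, $\operatorname{Spec}S\to\operatorname{Spec}R$ is an $\alpha_p$-torsor, so the punctured spectrum of $R$ is regular. The coordinate rings of the standard charts of $X$ are direct summands of regular rings, so they are strongly $F$-regular. Also $X$ is $\mathbb Q$-factorial, being a normal finite image of $\mathbb P=\mathbb P(1,\dots,p-1)$. Hence $X$ is klt.

The vector field $\partial$ is proportional to the Euler field at only finitely many points of $\mathbb P$, and $\mathbb P$ is well formed. So the punctured cone is a $\mathbb G_m$-torsor over $X$ in codimension one, and $\mathcal O_X(m)=\mathcal O_X(mA)$ for an ample Weil divisor $A$.

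The map $\mathbb P\to X$ is the quotient by the foliation $\mathcal O_{\mathbb P}(-1)\subset T_{\mathbb P}$. The pullback of $K_X$ therefore has degree
$$-p(p-1)/2+(p-1)<0,$$
so $X$ is Fano.

Finally, the torsor gives an exact sequence
$$0\to\mathcal O_X(-1)\to\widetilde{\ker\partial^2}(-1)\xrightarrow{\ \partial\ }\mathcal O_X\to0.$$
The section $1$ does not lift, because $S$ has no nonzero element of degree $-1$. Thus $H^1(X,\mathcal O_X(-A))\ne0$. In particular $c_{p-2}\ge p$.

### 5.2. Higher cohomology

Let $2\le i\le n-1$. By [Muk13], there are a smooth projective variety $Z$ of dimension $n-i+1$ and an ample divisor $N$ with $H^1(Z,\mathcal O_Z(-N))\ne0$. Choose an ample divisor $H$ with $H-K_Z$ ample. Let
$$\rho\colon X=\mathbb P(\mathcal O_Z^{\oplus(i-1)}\oplus\mathcal O_Z(H))\to Z,$$
with tautological class $\xi$, and let $E\in|\xi-\rho^*H|$ be the coordinate divisor. Then
$$-K_X\sim iE+\rho^*((i-1)H-K_Z)$$
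is big. Put $L=i\xi+\rho^*(N-H)$. For small rational $\epsilon>0$, the divisor
$$A=L-(1-\epsilon)E\sim_{\mathbb Q}(i-1+\epsilon)\xi+\rho^*(N-\epsilon H)$$
is ample, and $\lceil A\rceil=L$. Since $K_X+L\sim\rho^*(K_Z+N)$, Serre duality on $X$ and on $Z$ gives
$$H^i(X,\mathcal O_X(-L))\cong H^{n-i}(Z,\mathcal O_Z(K_Z+N))^\vee\cong H^1(Z,\mathcal O_Z(-N))\ne0.$$

**Remark 5.1.** The factor $p/c_n$ in Theorem 1.2 has the right order in $p$, as the ruled surfaces of [Ray78] and [Xie10] show. There one has a curve $Z$ with $K_Z\sim pN$ and $\deg N>0$, such that Frobenius is not injective on $H^1(Z,\mathcal O_Z(-N))$. The ruled surface $\rho\colon X\to Z$ has a section $\xi$ with $\xi^2=\deg N$, and a curve $\Gamma\sim p(\xi-\rho^*N)$ mapping to $Z$ by Frobenius.

Put $L=\Gamma+\rho^*N$. Restriction to $\Gamma$ shows that $H^1(X,\mathcal O_X(-L))\ne0$. However, $L-(1-1/p)\Gamma\equiv\xi$ is nef and big, and $(p-1)L-K_X\equiv(p-1+2/p)\Gamma$ is pseudo-effective.
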